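\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{M\"obius randomness and the moments of $\zeta'(\rho)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hughes, Keating, and O'Connell used random matrices to predict the moments of
$\zeta'(\rho)$. We show that their formula for the $2k$-th moment, for any
positive integer $k$, follows from an upper bound for one type of exponential
sum with the M\"obius function. So does the Keating--Snaith formula for the
$2k$-th moment of $\zeta(\frac12+it)$. A similar bound with several M\"obius
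variables implies that the zeros have GUE statistics. No main term is assumed:
the random matrix constants are forced by cancellation alone. For $k=1$ the
bound follows from the prime number theorem. For $k\ge2$ it remains a hypothesis.
\end{abstract}

\section{Introduction}

The subject of this paper is the asymptotic size of
\[
 J_k(T)=\sum_{0<\gamma\le T}|\zeta'(\rho)|^{2k}
 \qquad\text{and}\qquad
 I_k(T)=\int_0^T|\zeta(\tfrac12+it)|^{2k}\,dt ,
\]
where $k$ is a positive integer and $\rho=\frac12+i\gamma$ denotes a non-trivial
zero. We use the Riemann hypothesis (RH) freely. It was proved in November 2026
by Alp\"oge, with Claude, in a formally verified form; see
\cite[Theorem 1.1]{Ba}. A reader who prefers may add it to our hypotheses.

Put $L=\log\frac{T}{2\pi}$. The order of $J_k(T)$ was predicted by Gonek
\cite{G2} and Hejhal \cite{He}. The following precise forms are due to Hughes,
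Keating, and O'Connell \cite{HKO} and to Keating and Snaith \cite{KS}.

\medskip\noindent
{\bf Random Matrix Conjectures.} As $T\to\infty$,
\begin{equation}\label{conj}
 J_k(T)\sim a_k\frac{G^2(k+2)}{G(2k+3)}\,\frac{T}{2\pi}L^{(k+1)^2},
 \qquad
 I_k(T)\sim a_k\frac{G^2(k+1)}{G(2k+1)}\,TL^{k^2},
\end{equation}
where $G$ is Barnes' function and
$a_k=\prod_p(1-\frac1p)^{k^2}\sum_{m\ge0}d_k(p^m)^2p^{-m}$.
\medskip

Gonek \cite{G1} proved the formula for $J_1$; see \cite{DHP} for recent
refinements. Ng \cite{N1} found the order of $J_2$, and the order of $J_k$ is now
known by the lower bound of Milinovich and Ng \cite{MN} and the upper bound of
Kirila \cite{Ki}. The asymptotic formula is open for $J_k$ when $k\ge2$, and for
$I_k$ when $k\ge3$.

The conditional proofs known to us begin from another conjectured asymptotic
formula. Conrey and Snaith \cite{CS} evaluate $J_2$ using the ratios conjecture
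\cite{CFZ}, whose statement already contains the random matrix main terms. Ng
\cite{N2} and Ng, Shen, and Wong \cite{NSW} evaluate $I_3$ and $I_4$ using
conjectured formulae for additive divisor sums. For general $k$ there is the
heuristic approach of Conrey and Keating \cite{CK}. We show that, for every $k$,
it is enough to assume an upper bound. Write $e(x)=e^{2\pi ix}$.

\medskip\noindent
{\bf Hypothesis $S_k$.} {\it There is $c\in(0,1)$ with the following property.
Let $N,M_0,\dots,M_{2k}\ge\frac12$, let $X=NM_0\cdots M_{2k}\ge2$, and let $W$ be
smooth and supported in $[\frac12,2]^{2k+2}$. If $N\ge\exp((\log X)^c)$, then for
every $C>0$
\begin{equation}\label{Sk}
 \sum_{n,m_0,\dots,m_{2k}}\mu(n)\,e\big(k(nm_0\cdots m_{2k})^{1/k}\big)
 W\Big(\frac nN,\frac{m_0}{M_0},\dots,\frac{m_{2k}}{M_{2k}}\Big)
 \ll\frac{X^{\frac12+\frac1{2k}}}{(\log X)^{C}} .
\end{equation}
The constant depends on $k$, $C$, and bounds for the derivatives of $W$.}
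\medskip

Our main result is the following.

\begin{theorem}\label{t1}
Let $k$ be a positive integer. Hypothesis $S_k$ implies both formulae in
\eqref{conj}. In particular, $S_2$ implies
$J_2(T)\sim TL^9/(2880\pi^3)$, and $S_3$ implies $I_3(T)\sim42a_3TL^9/9!$.
\end{theorem}

When $k=1$ the phase in \eqref{Sk} is trivial, and $S_1$ follows from the prime
number theorem with its classical error term. For every $k$, RH and Mellin
inversion bound the sum by $X^{\frac12+\frac1{2k}+\epsilon}$. Thus $S_k$ asks us
only just to pass the RH bound; the ratios conjecture predicts a saving of a
power of $N$. Stated without any hypothesis, Theorem~\ref{t1} says that if
either formula in \eqref{conj} fails, then $\mu$ correlates with an explicit
sequence as strongly as RH allows, up to a factor $X^{o(1)}$.

We do not prove $S_k$ for any $k\ge2$, so the unconditional evaluation of
$J_2(T)$ remains open. The simplest case of $S_2$ asks for a saving over
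$X^{3/4}$ in a smoothed sum of $\mu(n)e(2\sqrt n)$. This is the barrier met in
Hypothesis S of Iwaniec, Luo, and Sarnak \cite{ILS}, from which we take the name.

The method also applies to the spacing of the zeros. Let $s=\frac12+it$, let
$\chi=\chi(s)$ be defined by $\zeta(s)=\chi(s)\zeta(1-s)$, and put
\[
 \zeta_\alpha=\zeta\Big(s+\frac{\alpha}{L}\Big),\qquad
 \langle f\rangle=\frac1T\int f(t)\,w\Big(\frac tT\Big)\,dt .
\]
Here $w\ge0$ is any fixed smooth function supported in $[1,3]$ with $\int w=1$.
Given $u\ge1$, $v\ge0$, numbers $N_i\ge\frac12$, and smooth functions $V_i$
supported in $[\frac12,2]$, set
\[
 \cD=\sum_{(n_1\cdots n_u,\ n_{u+1}\cdots n_{u+v})=1}
 \frac{\prod_{i=1}^{u+v}\mu(n_i)V_i(n_i/N_i)}
 {(n_1\cdots n_u)^{s}\,(n_{u+1}\cdots n_{u+v})^{1-s}} .
\]
Consider the estimate
\begin{equation}\label{canc}
 \big\langle q^{it}\chi^{-j}\zeta_{\alpha_1}\cdots\zeta_{\alpha_r}\,\cD\big\rangle
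 \ll L^{-C}
 \qquad\text{for }\ \exp(L^c)\le\max_iN_i\le\exp(CL^2).
\end{equation}
The constant may depend on everything except $T$ and the $N_i$, but on the $V_i$
only through bounds for their derivatives.

\medskip\noindent
{\bf Hypothesis $S^*$.} {\it For each $u\ge1$ and $v\ge0$ there is $c\in(0,1)$
such that \eqref{canc} holds with $j=v$ and $r=u+v$, for all $w$, all $C>0$, all
positive rationals $q$, and all $\alpha_i\in[1,2]$.}
\medskip

This is a statement of Chowla type. The coprimality condition prevents the signs
of two M\"obius variables from being paired off against each other.

\begin{theorem}\label{t2}
Hypothesis $S^*$ implies the GUE hypothesis. That is, for every $n$ and every
continuous, compactly supported $\Phi:\mathbb R^n\to\mathbb R$,
\[
 \frac1T\int_T^{2T}\sum_{\gamma_1,\dots,\gamma_n}
 \Phi\Big(\frac{L(\gamma_1-t)}{2\pi},\dots,\frac{L(\gamma_n-t)}{2\pi}\Big)dt
 \longrightarrow
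 \int_{\mathbb R^n}\Phi(x)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)dx .
\]
The zeros are listed with multiplicity, and the sum is over distinct members of
the list.
\end{theorem}

The idea of Theorem~\ref{t1} is to average a product of $2k+1$ zeta values
divided by $\zeta_\beta$. If long M\"obius sums cancel, the average is
asymptotically a polynomial in $\beta$. We cannot compute its coefficients
directly, since they are twisted moments of high order. However, an upper bound
that uses only RH (Lemma~\ref{growth}) shows that the degree is at most $k$. On
the other hand, at $2k+1$ values of $\beta$ the denominator cancels a factor of
the numerator and leaves a shifted $2k$-th moment. The resulting linear relations
determine that moment up to a constant (Lemma~\ref{rigid}).

The closest earlier result in spirit is that of Sawin \cite{Sa}, who deduces the
moment conjectures for a family over function fields from a cohomological
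vanishing hypothesis. Discarding long M\"obius sums is a familiar step in sieve
theory \cite{FI}, where the short sums are then evaluated from further
information. For unitary matrices, the polynomial dependence on the denominator
can be seen in the exact formulae of \cite{BG,CFZ}. The relation between ratios
and GUE is studied in \cite{CS2,Ro}, and Rodgers \cite{Ro} bounds moments of
ratios with fixed shifts. Our Lemmas~\ref{tail} and \ref{growth} adapt the
methods of Soundararajan \cite{So} and Harper \cite{Ha}.

\medskip\noindent
{\bf Notation.} For upper bounds we use $\E f=T^{-1}\int_{T/2}^{4T}f(t)\,dt$.
Implied constants may depend on $k$, $w$, and other fixed parameters, but never
on the variables $B,B',V,m$ of Section~2. Let $\xi$ be Riemann's function and put
$y_\gamma=L(t-\gamma)$. For $t\asymp T$ and $0<\re\alpha\le|\alpha|\le L$,
\begin{equation}\label{h}
 h(\alpha):=\frac1L\frac{\xi'}{\xi}\Big(s+\frac\alpha L\Big)
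 =\sum_\gamma\frac1{\alpha+iy_\gamma}
 =\frac12+\frac1L\frac{\zeta'}{\zeta}\Big(s+\frac\alpha L\Big)+O\Big(\frac1L\Big),
\end{equation}
where $\gamma$ and $-\gamma$ are summed together. For bounded real $\alpha$,
Stirling's formula gives
\begin{equation}\label{fe}
 \chi\Big(s+\frac\alpha L\Big)=\chi e^{-\alpha}\big(1+O(L^{-1})\big),\qquad
 \overline{\zeta_\alpha}=\chi^{-1}e^{-\alpha}\zeta_{-\alpha}\big(1+O(L^{-1})\big).
\end{equation}

For a tuple $\ba=(\alpha_i)$, let $\Sigma\ba$ be the sum of its entries and let
$\ba^{(i)}$ be the tuple with $\alpha_i$ deleted. For a set $S$ of indices put
\[
 E_S(\ba)=\exp\Big(-\sum_{j\in S}\alpha_j\Big)
 \prod_{i\notin S,\ j\in S}\frac1{\alpha_i-\alpha_j}.
\]
Note that $E_S(-\ba)=e^{\Sigma\ba}E_{S^c}(\ba)$. Define
\[
 \cM_k(\alpha_1,\dots,\alpha_{2k})=\sum_{|S|=k}E_S,\qquad
 \cR_k(\alpha_0,\dots,\alpha_{2k};\beta)=\sum_{|S|=k}E_S\prod_{j\in S}(\beta-\alpha_j).
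\]
These functions are symmetric in the $\alpha_i$ and have at worst simple poles
along $\alpha_i=\alpha_j$, so they are entire. Adding $b$ to all arguments
multiplies each of them by $e^{-kb}$. We have
\begin{equation}\label{model}
 \cR_k(\ba;\alpha_i)=\cM_k(\ba^{(i)}),\qquad
 \cM_k(\boldsymbol0)=\frac{G^2(k+1)}{G(2k+1)} .
\end{equation}
The first identity holds term by term. The second is standard, $\cM_k$ being the
scaled limit of the shifted $2k$-th moment of a unitary characteristic polynomial
\cite{CFKRS,KS}.

\subsection{Proof of Theorem 1}

We deduce the theorem from the following mean value result, which is proved in
Section~2.1, and from the upper bounds in Lemmas~\ref{point} and \ref{approx}.

\begin{proposition}\label{p1}
Assume $S_k$. Then, locally uniformly for $\ba\in\mathbb C^{2k}$,
\begin{equation}\label{MT}
 M_T(\ba):=L^{-k^2}\big\langle\chi^{-k}\zeta_{\alpha_1}\cdots\zeta_{\alpha_{2k}}\big\rangle
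 \longrightarrow a_k\cM_k(\ba).
\end{equation}
If $\alpha_0,\dots,\alpha_{2k}\in[1,2]$ are distinct, then, locally uniformly for
$\re\beta\ge1$,
\begin{equation}\label{RT}
 R_T(\ba;\beta):=L^{-k^2}\Big\langle\chi^{-k}
 \frac{\zeta_{\alpha_0}\cdots\zeta_{\alpha_{2k}}}{\zeta_\beta}\Big\rangle
 \longrightarrow a_k\cR_k(\ba;\beta).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem 1]
It suffices to prove the versions of \eqref{conj} weighted by $w$. Indeed, all
terms are non-negative, so we may approximate the indicator function of a dyadic
interval from above and below and then sum over such intervals. Since
$\chi^{-1}\zeta_0^2=|\zeta_0|^2$, the formula for $I_k$ is the case
$\ba=\boldsymbol0$ of \eqref{MT}.

For the sum over zeros, put
\[
 F_{\ba}(z)=\chi(z)^{-k}\prod_{i=1}^{2k}\zeta\Big(z+\frac{\alpha_i}L\Big),\qquad
 K_T(\ba)=\frac{2\pi}{TL^{k^2+1}}\sum_\rho w\Big(\frac\gamma T\Big)F_{\ba}(\rho).
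\]
Suppose first that the $\alpha_i$ are distinct, non-zero, and in
$(-\frac12,\frac12)$, and let $b=\frac32$. Apply the Cauchy--Pompeiu formula to
$w(\im z/T)F_{\ba}(z)\frac{\zeta'}{\zeta}(z)$ in the strip
$|\re z-\frac12|\le b/L$. On the support of the weight, its $\bar\partial$
derivative is $O(1/T)$, we have $F_{\ba}\ll T^\epsilon$, and the area integral of
$|\zeta'/\zeta|$ is $O(TL)$. Hence
\begin{equation}\label{lines}
 K_T(\ba)=L^{-k^2-1}\Big\langle
 \Big(F_{\ba}\frac{\zeta'}{\zeta}\Big)\Big(s+\frac bL\Big)
 -\Big(F_{\ba}\frac{\zeta'}{\zeta}\Big)\Big(s-\frac bL\Big)\Big\rangle+o(1).
\end{equation}
The functional equation and \eqref{fe} give
\begin{align*}
 -\frac{\zeta'}{\zeta}\Big(s-\frac bL\Big)
 &=L+\overline{\frac{\zeta'}{\zeta}\Big(s+\frac bL\Big)}+O(1),\\
 \overline{F_{\ba}\Big(s-\frac bL\Big)}
 &=e^{-\Sigma\ba}F_{-\ba}\Big(s+\frac bL\Big)\big(1+O(L^{-1})\big).
\end{align*}
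By Lemma~\ref{point}, both integrands in \eqref{lines} are
$\ll L|\zeta_2|^{2k}(1+|h(2)|)$. By Lemma~\ref{approx}, the error terms just
displayed and those in \eqref{fe} therefore contribute $o(1)$.

The first term of \eqref{lines} is thus
$-e^{kb}\partial_\beta R_T(b,\alpha_1+b,\dots,\alpha_{2k}+b;b)+o(1)$. By
\eqref{RT} it tends to $a_kQ(\ba)$, where
\[
 Q(\ba)=-\partial_\beta\cR_k(0,\ba;0)
 =\sum_{|S|=k}E_S\sum_{j\in S}\frac1{\alpha_j}
 +\varpi\sum_{|S|=k-1}E_S\prod_{i\notin S}\alpha_i^{-2}.
\]
Here $\varpi=(-1)^k\alpha_1\cdots\alpha_{2k}$, $E_S=E_S(\ba)$, and
$S\subset\{1,\dots,2k\}$. The second term, with its minus sign, tends to
$a_k\cM_k(\ba)+a_ke^{-\Sigma\ba}Q(-\ba)$. So the limit of $K_T(\ba)/a_k$ is
\begin{equation}\label{three}
 \sum_{|S|=k}E_S\Big(1+\sum_{j\in S}\frac1{\alpha_j}-\sum_{i\notin S}\frac1{\alpha_i}\Big)
 +\varpi\!\sum_{|S|=k-1}\!E_S\prod_{i\notin S}\alpha_i^{-2}
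 +\varpi\!\sum_{|S|=k+1}\!E_S\prod_{j\in S}\alpha_j^{-2}.
\end{equation}

We claim that \eqref{three} equals $\varpi\cM_{k+1}(\ba,0,0)$. In the sum
defining $\cM_{k+1}(\ba,x,y)$ let $x,y\to0$. The sets that contain both of the
new indices, or neither, give the second and third sums. The remaining sets pair
off to give $E_S\,(g(x,y)-g(y,x))/(y-x)$, where $|S|=k$ and
\[
 g(x,y)=e^{-x}\prod_{i\notin S}(\alpha_i-x)^{-1}\prod_{j\in S}(y-\alpha_j)^{-1}.
\]
This tends to $E_S\,(g_y-g_x)(0,0)$. Since $g(0,0)=1/\varpi$, we obtain the first
sum, and the claim follows.

By Lemma~\ref{approx} and H\"older's inequality, $K_T$ is uniformly bounded in
the polydisc $|\alpha_i|\le1$. By Vitali's theorem,
$K_T(\ba)\to a_k\varpi\cM_{k+1}(\ba,0,0)$ locally uniformly in its interior. Now
$\zeta'(\rho)=-\chi(\rho)\overline{\zeta'(\rho)}$, so the coefficient of
$\alpha_1\cdots\alpha_{2k}$ in $F_{\ba}(\rho)$ is
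$(-1)^kL^{-2k}|\zeta'(\rho)|^{2k}$. Comparing these coefficients gives
\[
 \sum_\rho w\Big(\frac\gamma T\Big)|\zeta'(\rho)|^{2k}
 \sim a_k\cM_{k+1}(\boldsymbol0)\frac{T}{2\pi}L^{(k+1)^2},
\]
and \eqref{model} completes the proof.
\end{proof}

\section{Lemmas}

The first five lemmas use RH and no other hypothesis. We begin with pointwise
inequalities.

\begin{lemma}\label{point}
Let $t\asymp T$.

\noindent$(i)$ If $0\le\alpha\le\beta\le L$, then
$|\zeta_\alpha|\ll e^{(\beta-\alpha)/2}|\zeta_\beta|$.

\noindent$(ii)$ If $0<\alpha\le\beta\le L$, then
$|h(\alpha)|\le2(\beta/\alpha)|h(\beta)|$.

\noindent$(iii)$ If $\beta>0$ is fixed and $\alpha\in\mathbb C$,
$|\alpha|\le\beta$, then
$|\zeta_\alpha|\ll|\zeta_\beta|\exp(|\im\alpha|\,|h(\beta)|)$.

\noindent$(iv)$ If $\beta,Y>0$ are fixed, then
$\#\{\gamma:|y_\gamma|\le Y\}\ll|h(\beta)|$.
\end{lemma}

\begin{proof}
We have $\re h(\beta)=\sum_\gamma\beta/(\beta^2+y_\gamma^2)>0$. This gives
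$(iv)$, and it gives $(i)$ on integrating \eqref{h}. For $(ii)$, use
$|\alpha+iy|\ge(\alpha/\beta)|\beta+iy|$ to get
\[
 |h(\alpha)-h(\beta)|\le\sum_\gamma\frac{\beta}{|\alpha+iy_\gamma||\beta+iy_\gamma|}
 \le\frac\beta\alpha\re h(\beta).
\]
For $(iii)$, the Hadamard product and the inequality $1+x\le e^x$ give
\[
 \Big|\frac{\xi(s+\alpha/L)}{\xi(s+\beta/L)}\Big|^2
 =\prod_\gamma\frac{|\alpha|^2+2y_\gamma\im\alpha+y_\gamma^2}{\beta^2+y_\gamma^2}
 \le\exp\big(-2\im\alpha\,\im h(\beta)\big).
\]
The ratio of the factors relating $\xi$ to $\zeta$ is $\asymp1$.
\end{proof}

Fix a smooth $\phi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to
$0$ on $[\frac12,\infty)$. For an integer $k\ge0$ define
\[
 D_B=\sum_n\frac{d_k(n)}{n^{s+B/L}}\,\phi\Big(\frac{\log n}{L}\Big),
\]
so that $D_B=1$ if $k=0$. We shall use the standard facts
\begin{equation}\label{dk}
 \sum_n\frac{d_k(n)^2}{n^{1+x}}\ll x^{-k^2}\quad(0<x\le1),\qquad
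 \sum_n\frac{d_k(n)^2}{n^{1+x}}\sim a_kx^{-k^2}\quad(x\to0^+),
\end{equation}
and Harper's theorem \cite{Ha} that RH implies $I_k(U)\ll U(\log U)^{k^2}$ for
$U\ge2$.

\begin{lemma}\label{approx}
Let $k\ge1$. For $1\le B\le L/4$,
\begin{equation}\label{app}
 \E|\zeta_B^k-D_B|^2\ll L^{k^2}e^{-B/2}.
\end{equation}
For bounded complex $\alpha$,
\begin{equation}\label{mom}
 \E|\zeta_\alpha|^{2k}\ll L^{k^2},\qquad \E|\zeta_2|^{2k}|h(2)|\ll L^{k^2}.
\end{equation}
For $|\alpha|\le1$ we have
$\sum_{T\le\gamma\le3T}|\zeta(\rho+\alpha/L)|^{2k}\ll TL^{k^2+1}$.
\end{lemma}

The last bound is due to Kirila \cite{Ki}; we include a short deduction.

\begin{proof}
Let $\widehat\phi(z)=-z^{-1}\int\phi'(x)e^{zx}dx$. Then
\[
 D_B=\frac1{2\pi i}\int_{(L)}\zeta_{B+z}^k\,\widehat\phi(z)\,dz .
\]
Move the line to $\re z=-B$. The pole at $z=0$ gives $\zeta_B^k$. The pole of the
zeta function has $|z|\asymp TL$ and contributes $O(1/T)$. On the new line,
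integration by parts gives $\widehat\phi(-B+iy)\ll e^{-B/4}(1+|y|)^{-3}$. By
Harper's theorem $\E|\zeta_{iy}|^{2k}\ll L^{k^2}(1+|y|)^2$, and \eqref{app}
follows from Minkowski's inequality.

By \eqref{app}, \eqref{dk}, and the mean value theorem for Dirichlet polynomials,
$\E|\zeta_B|^{2k}\ll L^{k^2}$ for fixed $B\ge1$. Lemma~\ref{point}$(iii)$,
applied with the real shift $\re\alpha$ at height $t+\im\alpha/L$, now gives the
first part of \eqref{mom}. By \eqref{h} and Cauchy's formula, $|\zeta_2h(2)|$ is
at most a constant times the mean of $|\zeta_\alpha|$ on $|\alpha-2|=1$.
H\"older's inequality gives the second part.

Finally, subharmonicity and Lemma~\ref{point}$(iii)$ give
\[
 \Big|\zeta\Big(\rho+\frac\alpha L\Big)\Big|^{2k}
 \ll\int_{-2}^2\!\int_{-2}^2\Big|\zeta\Big(\rho+\frac{x+iy}L\Big)\Big|^{2k}dx\,dy
 \ll L\int_{|t-\gamma|\le2/L}|\zeta_2|^{2k}dt .
\]
Sum over $\gamma$ and apply Lemma~\ref{point}$(iv)$ and \eqref{mom}.
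\end{proof}

Next we bound moments of sums over primes with respect to the weight
$|D_{B'}|^2$. In Lemmas~\ref{primes}--\ref{growth} the integer $k$ may be zero.

\begin{lemma}\label{primes}
Let $1\le B\le B'\le L/4$. Let $P=\sum_{n\le y}c(n)n^{-s}$ be supported on prime
powers, with $|c(n)|\le\min(1,B\log n/L)$, and suppose that
$\nu\ge1+\sum_p|c(p)|^2/p$. If $m\ge1$ is an integer and $y^m\le e^{L/2}$, then
\[
 \E|D_{B'}|^2|P|^{2m}\ll\Big(\frac L{B'}\Big)^{k^2}
 m\Big(\frac{m(\sqrt\nu+C)^2}{e}\Big)^m,
\]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
The polynomial $D_{B'}P^m$ has length at most $T$. Apply the mean value theorem,
and then increase the coefficients by replacing $c(n)$ with $|c(n)|$ and
$D_{B'}$ with its Euler product over $p\le T$. By Parseval's identity and
\eqref{dk},
\[
 \E|D_{B'}|^2|P|^{2m}\ll\Big(\frac L{B'}\Big)^{k^2}
 \mathbf E\Big|\sum_{p,j}|c(p^j)|p^{-j/2}z_p^j\Big|^{2m}.
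\]
Here the $z_p$ are independent random points on the unit circle, and $z_p$ has
density $g_p$ proportional to $|1-r_pz|^{-2k}$, where $r_p=p^{-1/2-B'/L}$. Thus
$g_p=1+O(r_p)$.

Let $x\ge0$, $\tau\in\mathbb C$, and $U=2\re(\tau xz_p^j)$. For the uniform
measure, $U$ has mean zero and $e^U$ has mean at most $e^{|\tau|^2x^2}$. Since
$e^U-1-U\ge0$,
\[
 \mathbf Ee^U\le1+Cr_p|\tau|x+(1+Cr_p)(e^{|\tau|^2x^2}-1)
 \le\exp\big(Cr_p|\tau|x+(1+Cr_p)|\tau|^2x^2\big).
\]
Let $Z$ be the part of the sum with $j=1$, and put $x_p=|c(p)|p^{-1/2}$. Then
\[
 \sum_pr_px_p\le\frac BL\sum_p\frac{\log p}{p^{1+B'/L}}\ll1,\qquad
 \sum_pr_px_p^2\ll1.
\]
Hence $\mathbf Ee^{2\re(\tau Z)}\ll e^{\nu'|\tau|^2}$ with $\nu'=\nu+O(1)$. The
average of $e^{2\re(\tau Z)}$ over $\arg\tau$ is at least $|\tau Z|^{2m}/m!^2$.
Taking $|\tau|^2=m/\nu'$, we get $\mathbf E|Z|^{2m}\ll m(m\nu'/e)^m$. The same
argument applies to the terms with $j=2$, with $\nu'=O(1)$. The terms with
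$j\ge3$ sum to $O(1)$. Minkowski's inequality finishes the proof.
\end{proof}

Put $X_B=\log|\zeta_2/\zeta_B|$. By Lemma~\ref{point}$(i)$,
\begin{equation}\label{triv}
 X_B\le B/2+O(1)\qquad(2\le B\le L).
\end{equation}
We now bound the upper tail of $X_B$.

\begin{lemma}\label{tail}
$(i)$ Let $0<\epsilon<1$, and let $B_0\le B\le B'\le L/4$, where $B_0$ is large
in terms of $k$ and $\epsilon$. For $V\ge\frac14\log B$,
\begin{equation}\label{tl}
 \E\big(|D_{B'}|^2\mathbf 1_{X_B>V}\big)\ll\Big(\frac L{B'}\Big)^{k^2}
 \Big(e^{-(1-\epsilon)V^2/\log B}+e^{-V/\epsilon}\Big).
\end{equation}
Consequently, for fixed $r\ge1$ and large $B\le B'\le L/4$,
\begin{equation}\label{expm}
 \E|D_{B'}|^2e^{rX_B}\ll(L/B')^{k^2}B^{(r^2+1)/4}.
\end{equation}
$(ii)$ There is $\eta_0>0$ such that $\E\exp(\eta_0|h(3)|)\ll1$.
\end{lemma}

\begin{proof}
Let $2\le\lambda\le L/4$ and $x=e^{L/\lambda}$. Selberg's formula
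\cite[\S14.21]{Ti} states that, on RH, for $\sigma\ge\frac12+\lambda/L$,
\begin{equation}\label{sel}
 -\frac{\zeta'}{\zeta}(\sigma+it)=\sum_{n\le x^2}\frac{\Lambda_x(n)}{n^{\sigma+it}}
 +O\big(x^{1/2-\sigma}(|P_0|\log x+L)\big),
\end{equation}
where $0\le\Lambda_x(n)\le\Lambda(n)$ and
$P_0=(\log x)^{-1}\sum_{n\le x^2}\Lambda_x(n)n^{-s-\lambda/L}$.

$(i)$ By \eqref{triv} we may assume that $V\le B$. Choose $A$ large in terms of
$\epsilon$, then $B_0$ large in terms of $A$ and $k$, and put $\lambda=V/A$. Use
Lemma~\ref{point}$(i)$ between the shifts $2$ and $\lambda$, and integrate
\eqref{sel} between the shifts $\lambda$ and $B$. This gives
\[
 X_B\le\re(P_1+P_2)+O(|P_0|+\lambda),\qquad
 P_1+P_2=\sum_{2\le n\le x^2}\frac{\Lambda_x(n)}{\log n}\,
 \frac{n^{-\lambda/L}-n^{-B/L}}{n^s},
\]
where $P_1$ contains the terms with $n\le x^{2/A^3}$. Lemma~\ref{primes} applies
to $P_0$ and $P_2$ with $\nu=O(\log A)$ and $m\le\lambda/4$. It applies to $P_1$
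with $\nu=\log B+O(1)$ and $m\le A^2V/4$.

If $X_B>V$, then $|P_0|>\lambda$, or $|P_2|>\lambda$, or $|P_1|>V_1$, where
$V_1=(1-O(1/A))V$. Apply Markov's inequality, omitting the common factor
$(L/B')^{k^2}$. In the first two cases take $m=\lfloor\lambda/4\rfloor$. The bound
is $m(O_A(1)/\lambda)^m$, which is at most $e^{-V/\epsilon}$ since $V$ is large.
In the third case take
\[
 m=\Big\lfloor\min\Big(\frac{V_1^2}{(\sqrt\nu+C)^2},\frac{A^2V}4\Big)\Big\rfloor .
\]
The bound is $me^{-m}$. Since $m\gg\log B$, this proves \eqref{tl}.

The set where $X_B\le\frac14\log B$ contributes $O((L/B')^{k^2}B^{r/4})$ to
\eqref{expm}. For the rest, integrate \eqref{tl} against $e^{rV}$, with
$\epsilon$ small in terms of $r$.

$(ii)$ For $1\le m\le L/16$ take $\lambda=4m$. Lemma~\ref{point}$(ii)$ and
\eqref{sel} give $h(3)\ll\lambda|h(\lambda)|\ll\lambda+|P_0|$.
Lemma~\ref{primes}, with $k=0$ and $B=B'=\lambda$, then gives
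$\E|h(3)|^{2m}\le(Cm)^{2m}$. This also holds for $m>L/16$, because
$h(3)\ll L|h(L)|\ll L$. Sum the power series of $\cosh(\eta_0|h(3)|)$.
\end{proof}

The next lemma is our main estimate. What matters is that the exponent of $B$ is
less than $k+1$.

\begin{lemma}\label{growth}
Let $k\ge0$ be an integer. For large $T$ and $B_0(k)\le B\le L/4$,
\[
 \E\frac{|\zeta_2|^{2k+1}}{|\zeta_B|}\ll L^{k^2}B^{k+\frac12}.
\]
\end{lemma}

\begin{proof}
Put $\eta=1/(24(k+1))$ and $b_i=2^iB$ for $0\le i\le I$, where
$L/8<b_I\le L/4$. On RH we have $\zeta_2\ll T^{\epsilon}$ and
$1/\zeta_{b_I}\ll T^\epsilon$ \cite[\S14.2]{Ti}. So $X_{b_I}\le\eta b_I$ for all
$t\in[T/2,4T]$. Let $\mathcal T_i$ be the set of $t$ for which $i$ is the least
index with $X_{b_i}\le\eta b_i$. On $\mathcal T_i$ we use
\begin{equation}\label{split}
 \frac{|\zeta_2|^{2k+1}}{|\zeta_B|}
 \le2\big(|\zeta_{b_i}^k-D_{b_i}|^2+|D_{b_i}|^2\big)\exp(2kX_{b_i}+X_B).
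\end{equation}
On this set $X_B\le b_i/4+O(1)$, by definition if $i=0$ and by \eqref{triv} if
$i\ge1$. The exponential is therefore $O(e^{b_i/3})$. By \eqref{app}, the first
term in \eqref{split} contributes $\ll L^{k^2}\sum_ie^{-b_i/6}\ll L^{k^2}$ in
all. This term is absent when $k=0$.

For $i=0$, \eqref{expm} with $r=2k+1$ shows that the second term contributes
\[
 \ll(L/B)^{k^2}B^{((2k+1)^2+1)/4}=L^{k^2}B^{k+\frac12}.
\]
For $i\ge1$ we have $X_{b_{i-1}}>\eta b_{i-1}$ on $\mathcal T_i$. By H\"older's
inequality the second term contributes
\[
 \ll\Big(\E|D_{b_i}|^2e^{6kX_{b_i}}\cdot\E|D_{b_i}|^2e^{3X_B}\cdot
 \E|D_{b_i}|^2\mathbf 1_{X_{b_{i-1}}>\eta b_{i-1}}\Big)^{1/3}.
\]
By Lemma~\ref{tail} this is $\ll L^{k^2}b_i^{O(1)}e^{-\eta b_{i-1}/3}$, and the
sum over $i$ is $O(L^{k^2})$.
\end{proof}

We turn to the use of the hypotheses. The standard lower bound for $|\zeta|$ on
RH \cite[Theorem 13.23]{MV} implies that
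\begin{equation}\label{inv}
 1/\zeta(\sigma+iy)\ll(T+|y|)^{O(1)}
 \qquad\Big(\sigma\ge\frac12+\frac1{2L}\Big).
\end{equation}
From now on $U$ is a fixed smooth function equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. We form dyadic partitions of unity from $U(x)-U(2x)$.

\begin{lemma}\label{transfer}
Hypothesis $S_k$ implies that \eqref{canc} holds with
$(j,r,u,v,q)=(k,2k+1,1,0,1)$, for some $c<1$, all $C$, and all
$\alpha_i\in[1,2]$.
\end{lemma}

\begin{proof}
Write $N=N_1$ and $\cD(z)=\sum_n\mu(n)n^{-z}V_1(n/N)$. Suppose first that
$N>T^{k+1}$. Mellin inversion and \eqref{inv} give
$\cD(z)\ll N^{1/L}T^{O(1)}\ll T^{O(1)}$ for $\re z\ge\frac12$ and
$\im z\asymp T$. On the line $\re z=k+3$ we have
\[
 \chi(z)^{-k}\cD(z)\ll T^{k(k+5/2)}N^{-k-2}\ll T^{-2}.
\]
Extend $w(t/T)$ to the strip between these lines by its Taylor polynomial of
order $J$, so that its $\bar\partial$ derivative is $O(T^{-J-1})$. For large $J$,
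Green's theorem shows that the average in \eqref{canc} is $O(1/T)$.

Now let $N\le T^{k+1}$. For $t\asymp T$ and any $A$,
\[
 \zeta_\alpha=\sum_mm^{-s-\alpha/L}U(m/T^2)+O(T^{-A}).
\]
By Stirling's formula $\chi^{-1}=(t/2\pi e)^{it}g(t)$, with $t^lg^{(l)}(t)\ll_l1$.
The phase $kt\log(t/2\pi e)-t\log y$ has one stationary point, at
$t=2\pi y^{1/k}$, where its value is $-2\pi ky^{1/k}$. The method of stationary
phase \cite[\S7.7]{Ho} gives, uniformly for $y\ge1$,
\[
 \langle\chi^{-k}y^{-it}\rangle=T^{-1/2}e(-ky^{1/k})\,w_T(y/T^k)+O(T^{-A}).
\]
Here $w_T$ is supported in a fixed compact subset of $(0,\infty)$, and each of
its derivatives is bounded independently of $T$.

Apply this with $y=nm_0\cdots m_{2k}$ and partition each $m_i$ dyadically. Apart
from a negligible error, we obtain $O(L^{2k+1})$ conjugates of sums of the form
\eqref{Sk}. Each has $X\asymp T^k$ and is multiplied by
$O((TX)^{-1/2})=O(X^{-\frac12-\frac1{2k}})$. The lemma follows, with any $c<1$
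larger than the constant in $S_k$.
\end{proof}

The Dirichlet series associated with $\cD$ is
\[
 H_t(\mathbf z)=\sum_{(n_1\cdots n_u,\ n_{u+1}\cdots n_{u+v})=1}
 \frac{\prod_i\mu(n_i)n_i^{-z_i}}{(n_1\cdots n_u)^s(n_{u+1}\cdots n_{u+v})^{1-s}}
 =\prod_p(X_p+Y_p-1),
\]
where $X_p=\prod_{l\le u}(1-p^{-s-z_l})$ and $Y_p=\prod_{l>u}(1-p^{s-1-z_l})$.
Since
\[
 \frac{X_p+Y_p-1}{X_pY_p}=1-\Big(\frac1{X_p}-1\Big)\Big(\frac1{Y_p}-1\Big),
\]
we have
\begin{equation}\label{H}
 H_t(\mathbf z)=\frac{\cA_t(\mathbf z)}
 {\prod_{l\le u}\zeta(s+z_l)\prod_{l>u}\zeta(1-s+z_l)
 \prod_{l\le u<l'}\zeta(1+z_l+z_{l'})}.
\end{equation}
Here $\cA_t$ is an Euler product whose factors are $1+O(p^{-3/2})$, uniformly in
$t$ and in $\re z_i\ge0$. By RH, $H_t$ is holomorphic for $\re z_i>0$. If
$(u,v)=(1,0)$, then $H_t(z)=1/\zeta(s+z)$.

\begin{lemma}\label{poly}
Let $\Pi=\chi^{-j}\zeta_{\alpha_1}\cdots\zeta_{\alpha_r}$, and suppose that
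\eqref{canc} holds for this $\Pi$, for given $u,v,q,c$, and for all $C$. Fix real
numbers $\beta_2,\dots,\beta_{u+v}\ge1$. There are polynomials $p_T$ of degree at
most $d$, where $d$ depends only on $c,r,u,v$, such that
\[
 L^{uv}\Big\langle q^{it}\,\Pi\,
 H_t\Big(\frac{\beta_1}L,\dots,\frac{\beta_{u+v}}L\Big)\Big\rangle
 =p_T(\beta_1)+o(1),
\]
locally uniformly for $\re\beta_1\ge1$.
\end{lemma}

\begin{proof}
Let $H$ denote the value of $H_t$ in the statement, and let $H^{Z}$ be the finite
sum obtained by inserting the weight $\prod_iU(n_i/Z)$ in its series. Write each
weight as a Mellin integral and move each line of integration to real part
$-1/(2L)$. By \eqref{H} and \eqref{inv},
\[
 H^Z=H+O\big(T^{O(1)}Z^{-1/(2L)}\big).
\]
Take $Z=\exp(C_1L^2)$, with $C_1$ so large that the error is $O(1/T)$. This is
negligible, as $\Pi\ll T^\epsilon$.

Choose $Y\in[\exp(L^c),2\exp(L^c)]$ with $Z/Y$ a power of $2$. Then $H^Z-H^Y$ is
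a sum of $O(L^{2(u+v)})$ polynomials $\cD$ with $Y<\max N_i\le Z$. Each is
multiplied by $\prod_i N_i^{-\beta_i/L}\ll1$, the factors
$(n_i/N_i)^{-\beta_i/L}$ being absorbed in the $V_i$. By \eqref{canc} we may
therefore replace $H$ by $H^Y$.

Differentiating $H^Y$ with respect to $\beta_1$ multiplies each coefficient by
$O(L^{c-1})$. The frequencies in $H^Y$ are logarithms of reduced fractions $n/n'$
with $n,n'\le T^{o(1)}$, so they are $T^{-o(1)}$-spaced. The mean value theorem
gives
\[
 \E\big|\partial_{\beta_1}^{d+1}H^Y\big|^2
 \ll L^{2(c-1)(d+1)}\sum_{n,n'\le T}\frac{d_u(n)^2d_v(n')^2}{nn'}
 \ll L^{2(c-1)(d+1)+u^2+v^2}.
\]
Also $\E|\Pi|^2\ll L^{r^2}$ by \eqref{mom}. If $d$ is large in terms of
$c,r,u,v$, then Cauchy's inequality shows that the $(d+1)$-st derivative of
$L^{uv}\langle q^{it}\Pi H^Y\rangle$ is $o(1)$. Take for $p_T$ its Taylor
polynomial at $\beta_1=1$.
\end{proof}

Our last lemma characterizes the random matrix main term.

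\begin{lemma}\label{rigid}
Let $M$ be a symmetric entire function of $2k$ variables with the following
properties.

\noindent$(a)$ $\overline{M(-\ba)}=e^{\Sigma\ba}M(\ba)$ for real $\ba$.

\noindent$(b)$ For any distinct $\alpha_0,\dots,\alpha_{2k}\in[1,2]$, there is a
polynomial $R$ of degree at most $k$ with $R(\alpha_i)=M(\ba^{(i)})$ for all $i$.

\noindent Then $M$ is a constant multiple of $\cM_k$.
\end{lemma}

\begin{proof}
For distinct real $\alpha_0,\dots,\alpha_{2k}$ put
$c_i=M(\ba^{(i)})/\prod_{l\ne i}(\alpha_i-\alpha_l)$. We claim that
\begin{equation}\label{rel}
 \sum_{i=0}^{2k}c_i\alpha_i^j=0\quad\text{and}\quad
 \sum_{i=0}^{2k}c_i\alpha_i^je^{-\alpha_i}=0\qquad(0\le j<k).
\end{equation}
If the $\alpha_i$ lie in $[1,2]$, the first sum is a divided difference of order
$2k$ of the polynomial $x^jR(x)$, which has degree less than $2k$. So it
vanishes, and by analytic continuation it vanishes for all distinct $\alpha_i$.
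Replace $\ba$ by $-\ba$, take complex conjugates, and use $(a)$. This gives the
second relation.

A non-zero function $f(x)+g(x)e^{-x}$, with $f,g$ real polynomials of degree less
than $k$, has at most $2k-1$ real zeros. To see this, differentiate $k$ times and
use Rolle's theorem. Hence any $2k$ of the $2k+1$ columns of the linear system
\eqref{rel} are independent. So if one $c_i$ is zero, all of them are.

By \eqref{model}, $\cM_k$ also satisfies $(a)$ and $(b)$. Thus \eqref{rel} holds
for $M-\kappa\cM_k$, for any $\kappa\in\mathbb C$. Choose $\kappa$ so that this
function vanishes at one real tuple with distinct entries. By the previous
paragraph, it still vanishes if any one entry is replaced by a new real number.
Repeating this, we find that it vanishes at all real tuples with distinct
entries, and hence identically.
\end{proof}

\subsection{Proof of Proposition 1}

\begin{proof}
By \eqref{mom} and H\"older's inequality, the entire functions $M_T$ are locally
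uniformly bounded. It suffices to identify the limit $M$ along any sequence of
$T$ on which they converge. It is symmetric, and it satisfies condition $(a)$ of
Lemma~\ref{rigid} by \eqref{fe}.

Fix distinct $\alpha_0,\dots,\alpha_{2k}\in[1,2]$. By Lemmas~\ref{transfer} and
\ref{poly},
\[
 R_T(\ba;\beta)=p_T(\beta)+o(1)
\]
locally uniformly for $\re\beta\ge1$, with polynomials $p_T$ of bounded degree.
Lemma~\ref{point}$(i)$ gives $\zeta_{\alpha_i}\ll|\zeta_2|$. Hence, by
Lemma~\ref{growth},
\[
 \limsup_{T\to\infty}|p_T(B)|\ll B^{k+\frac12}\qquad(B\ge B_0).
\]
It follows that the coefficients of $p_T$ are bounded, and that any limit $R$ of
these polynomials has degree at most $k$. Since
$R_T(\ba;\alpha_i)=M_T(\ba^{(i)})$ exactly, we have $R(\alpha_i)=M(\ba^{(i)})$.
This is condition $(b)$, so $M=\kappa\cM_k$ for some $\kappa$.

To find $\kappa$, let $\ba_B$ consist of $k$ entries $B$ and $k$ entries $-B$,
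where $B$ is large and fixed. By \eqref{fe},
$M(\ba_B)=e^{kB}\lim L^{-k^2}\langle|\zeta_B|^{2k}\rangle$. Since $D_B$ has length
at most $\sqrt T$,
\[
 \langle|D_B|^2\rangle=\sum_n\frac{d_k(n)^2}{n^{1+2B/L}}
 \phi\Big(\frac{\log n}L\Big)^2+o(1).
\]
We may delete $\phi$ at a cost of $O(e^{-B/4}L^{k^2})$, because
$n^{-B/L}\le e^{-B/4}$ wherever $\phi\ne1$. So \eqref{dk} and \eqref{app} give
\[
 M(\ba_B)=e^{kB}\big(a_k(2B)^{-k^2}+O(e^{-B/4})\big).
\]

On the other hand,
\[
 \cM_k(\ba_B)=e^{kB}\big((2B)^{-k^2}+O(e^{-2B})\big).
\]
To see this, add $lz$ to the $l$-th entry and average over $|z|=1$. The term in
which $S$ consists of the negative entries is holomorphic for $|z|\le1$ and gives
the main term. Every other $E_S$ is $O(e^{(k-2)B})$ on the circle. Letting
$B\to\infty$, we obtain $\kappa=a_k$, which proves \eqref{MT}.

Finally, $R(\beta)$ and $a_k\cR_k(\ba;\beta)$ have degree at most $k$ and agree
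at $2k+1$ points. They are therefore equal, and \eqref{RT} follows.
\end{proof}

\subsection{Proof of Theorem 2}

\begin{proof}
Let $u,v\ge0$. For real $\beta_l,\delta_m\ge3$ and $\ba\in(-3,3)^{u+v}$, we first
prove that
\begin{equation}\label{ratio}
 R_T^{u,v}:=\Big\langle
 \frac{\chi^{-v}\zeta_{\alpha_1}\cdots\zeta_{\alpha_{u+v}}}
 {\zeta_{\beta_1}\cdots\zeta_{\beta_u}\,
 \overline{\zeta_{\delta_1}\cdots\zeta_{\delta_v}}}\Big\rangle
 \longrightarrow\cR^{u,v},
\end{equation}
where
\[
 \cR^{u,v}=\sum_{|S|=v}E_S(\ba)\,
 \frac{\prod_{l}\prod_{j\in S}(\beta_l-\alpha_j)\
 \prod_{m}\prod_{i\notin S}(\delta_m+\alpha_i)}{\prod_{l,m}(\beta_l+\delta_m)} .
\]
By Lemmas~\ref{point} and \ref{tail}$(ii)$, the functions $R_T^{u,v}$ are
uniformly bounded in a complex neighbourhood of $(-3,3)^{u+v}$. The function
$\cR^{u,v}$ is entire in $\ba$. By Vitali's theorem, we may assume that the
$\alpha_i$ are distinct and lie in $[1,2]$.

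Let $u\ge1$, and assume \eqref{ratio} for $(u-1,v)$. Regard $\beta=\beta_1$ as a
variable in $[\min\alpha_i,\infty)$, and put
\[
 \Psi_T(\beta)=R_T^{u,v}\prod_{m=1}^v(\beta+\delta_m).
\]
Let $\Theta$ be the integrand in \eqref{ratio}. By Lemma~\ref{point}$(i)$ it is
bounded, locally uniformly in $\beta$. We claim that on each compact interval,
the distance from $\Psi_T$ to the polynomials of degree at most $d$ tends to
zero, where $d$ is given by Lemma~\ref{poly}.

The Euler product in \eqref{H} converges uniformly. So as $\mathbf z\to\mathbf0$,
it tends uniformly in $t$ to $\cA((p^{-it})_p)$, where $\cA$ is a continuous
function on the infinite torus. Moreover $\cA\ne0$ almost everywhere, because
each $X_p+Y_p-1$ is a Laurent polynomial in $p^{-it}$ with constant term $1$. By
\eqref{H}, Hypothesis $S^*$, and Lemma~\ref{poly}, the claim is true with
$\langle\Theta\rangle$ replaced by $\langle\psi\cA\Theta\rangle$, for any
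trigonometric polynomial $\psi$ on the torus. By approximating
$\overline{\cA}/(|\cA|^2+\eta)$ with $\eta$ small, we can choose $\psi$ so that
$\int|\psi\cA-1|$ is as small as we please. By the Kronecker--Weyl theorem,
$\langle|\psi\cA-1|\rangle$ tends to this integral. As $\Theta$ is bounded and $d$
does not depend on $\psi$, the claim follows.

Thus every sequence of $T$ has a subsequence along which $\Psi_T$ converges,
locally uniformly, to a polynomial $\Psi$. At $\beta=B$ we have
$\Theta\ll|\zeta_2/\zeta_B|$, so Lemma~\ref{growth} with $k=0$ gives
$\Psi(B)\ll B^{v+1/2}$. Hence $\deg\Psi\le v$. The function
$\cR^{u,v}\prod_m(\beta+\delta_m)$ is also a polynomial in $\beta$ of degree at
most $v$. At $\beta=\alpha_i$, both sides of \eqref{ratio} reduce exactly to the
case $(u-1,v)$ with $\alpha_i$ deleted. So the two polynomials agree at
$u+v\ge v+1$ points, and \eqref{ratio} holds for $(u,v)$.

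The case $(0,0)$ is trivial, so we obtain $R_T^{u,0}\to1$ for all $u$. Taking
conjugates and using \eqref{fe} gives $R_T^{0,v}\to e^{-\Sigma\ba}=\cR^{0,v}$.
Induction on $u$ now proves \eqref{ratio} in general.

It remains to pass from ratios to zeros. Let $g$ be a Haar distributed unitary
matrix of size $N$, and put $\Lambda_\alpha=\det(1-e^{-\alpha/N}g)$. The ratios
theorem for the unitary group \cite{BG,CFZ} shows that \eqref{ratio} also holds,
as $N\to\infty$, with $\zeta_\alpha$ and $\chi$ replaced by $\Lambda_\alpha$ and
$\det(-g)$. The second formula in \eqref{fe} holds exactly in this model, and the
analogue of $h$ is
\[
 h_N(\alpha)=\frac12+\frac{d}{d\alpha}\log\Lambda_\alpha
 =\sum_\theta\frac1{\alpha-iN\theta}.
\]
The sum is taken symmetrically over all real $\theta$ such that $e^{i\theta}$ is
an eigenvalue of $g$.

Choose $t$ at random with density $T^{-1}w(t/T)$. The random holomorphic
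functions $h$ and $h_N$ have positive real part in $\re\alpha>0$. Their values at
$\alpha=3$ are bounded in mean square, by Lemma~\ref{tail}$(ii)$ and by the bound
$\mathbf E|\operatorname{tr}g^j|^2\le j$. So both families are tight for locally
uniform convergence. For $0<\alpha<3$ the variables
\[
 \zeta_\alpha/\zeta_3=\exp\Big(\int_3^\alpha\big(h(x)-\tfrac12\big)dx\Big)+o(1)
\]
are uniformly bounded, as are their matrix analogues. By \eqref{ratio} and
\eqref{fe}, all joint moments of these variables and their conjugates have the
same limits in the two settings. Bounded variables are determined in law by their
moments, and a holomorphic function is determined by its values on an interval.
Hence $h$ and $h_N$ have the same limit in law.

The boundary measure of a positive harmonic function depends continuously on the
function, in the vague topology. For $\pi^{-1}\re h$ this measure counts the
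points $L(\gamma-t)$, and for $\pi^{-1}\re h_N$ it counts the points $N\theta$.
The points $N\theta/2\pi$ converge in law to the sine process, so the points
$L(\gamma-t)/2\pi$ do too. By Lemmas~\ref{point}$(iv)$ and \ref{tail}$(ii)$, the
number of points in a fixed interval has bounded moments of every order.
Therefore the correlation sums converge as well. The same moment bounds allow us
to replace $w$ by the indicator function of $[1,2]$, and Theorem~\ref{t2} is
proved.
\end{proof}

\end{document}
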